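\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Singularities without self-similarity]{Convex variational problems whose singularities are never self-similar}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n \geq 3$ we construct a smooth uniformly convex functional that has singular minimizers, none of which is self-similar. More generally, given any smooth flow on a compact set, we construct a functional for which rescaling at every singular point of every Lipschitz minimizer follows that flow.
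\end{abstract}
\maketitle

\section{Introduction}
We study minimizers $w : \Omega \subset \R^n \to \R^m$ of
\begin{equation}\label{Functional}
\int F(Dw)\,dx,
\end{equation}
where $F$ is smooth and $\lambda I \leq D^2F \leq \Lambda I$ for some $\lambda, \Lambda > 0$. We call such $F$ uniformly convex. We also treat the larger class of systems
\begin{equation}\label{System}
\Div \mathcal{A}(Dw) = 0,
\end{equation}
where $\mathcal{A}$ is smooth, $D\mathcal{A}\,\xi \cdot \xi \geq \lambda|\xi|^2$ and $|D\mathcal{A}| \leq \Lambda$. Solutions are weak solutions in $H^1_{loc}$. For $\mathcal{A} = DF$ they are the same as local minimizers. A point is singular if $w$ is not smooth in any neighborhood of it.

There are no singular points if $n = 2$ \cite{Mo} or $m = 1$ \cite{DG}, \cite{Na}, or under special hypotheses such as radial structure \cite{U} or small ellipticity ratio \cite{Ko}. The first singular minimizer is due to Ne\v{c}as \cite{Ne}. Examples in lower dimensions, and with stronger singularities, were given in \cite{HLN}, \cite{SY1}, \cite{SY2} and \cite{MS}. All of them are homogeneous. In related problems one has to let dilations act together with rotations. Spiraling solutions are used by Frehse \cite{F} for complex elliptic equations, and by Mooney \cite{M2} to reach the optimal singularities of complex parabolic equations. In the nonconvex setting, one-homogeneous solutions in the plane are linear \cite{Ph}, and yet polyconvex functionals can have singular minimizers there \cite{GT}.

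Regularity proofs often run in the opposite direction. For minimal surfaces \cite{Fe} and harmonic maps \cite{SU}, every singularity produces a homogeneous one, so a Liouville theorem for self-similar solutions gives full regularity. This rests on monotonicity formulas, which are not available for (\ref{Functional}). The known substitute \cite{GN} requires a Liouville theorem for all entire Lipschitz solutions. Still, in \cite{M2} the self-similar examples and the self-similar Liouville theorem meet exactly at the limit of the general theory. This raises a basic question. If a system has a singular solution, must it have a self-similar one?

We show that it need not, even when spiraling and discrete self-similarity are allowed. In fact one can prescribe the scaling dynamics at singular points arbitrarily, and force every singularity to obey it. Non-unique blow-ups for a particular solution \cite{Wh}, and the embedding of a given flow into a differential equation \cite{T}, have precedents in other problems. The corresponding step is short here. The main point is to classify the singularities of \emph{all} solutions, with no symmetry assumption, for a system that does have singular solutions. To our knowledge no such classification was available for (\ref{Functional}) or (\ref{System}).

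\section{Results}
Throughout, $n \geq 3$, $r = |x|$ and $\nu = x/r$. Let $V$ be the space of traceless symmetric $n \times n$ matrices, and $N = \dim V$. Our starting point is the Ne\v{c}as map, in the traceless form of \cite{HLN}, \cite{SY1}:
$$u_0(x) = rY(\nu), \qquad Y(\nu) = \sqrt{\tfrac{n}{n-1}}\left(\nu \otimes \nu - \tfrac{1}{n}I\right) \in V.$$

Let $X$ be a smooth vector field on $\R^d$, and let $\Gamma \subset \R^d$ be a compact invariant set. Any smooth flow on a closed manifold arises in this way. For $\epsilon > 0$ and $z \in \Gamma$, let $\zeta_z$ solve $\zeta' = \epsilon X(\zeta)$ with $\zeta(0) = z$. Define
\begin{equation}\label{Models}
v_z(x) = \zeta_z(\log r) \otimes x, \qquad w_z = (u_0,\, v_z,\, 0),
\end{equation}
where the last entry stands for some auxiliary components. The maps $w_z$ are Lipschitz, and singular only at $0$. Rescaling acts on them as the flow:
$$e^{-s}w_z(e^sx) = w_{\zeta_z(s)}(x).$$
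A blow-up of $w$ at $x_0$ is a locally uniform limit of $t^{-1}(w(x_0 + tx) - w(x_0))$ along a sequence $t \to 0$. Note that every system (\ref{System}) is invariant under the reflection $w(x) \mapsto -w(-x)$.

Our main result is:
\begin{thm}\label{Main}
Let $n \geq 3$, let $X$ and $\Gamma$ be as above, and let $m = N + nd + nN$. For all small $\epsilon > 0$ there is a smooth uniformly convex $F$ on $\R^{m \times n}$ such that:
\begin{enumerate}
\item[(a)] For each $z \in \Gamma$, the map $w_z$ is a minimizer.
\item[(b)] Every Lipschitz minimizer has a discrete singular set. Each of its blow-ups at a singular point equals $w_z$ for some $z \in \Gamma$, up to the reflection and to a linear map in the auxiliary components.
\end{enumerate}
More generally, let $x_0$ be a singular point of any minimizer $w$, and suppose that
\begin{equation}\label{TypeOne}
\liminf_{t \to 0} \avg_{B_t(x_0)} |Dw|^2 < \infty.
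\end{equation}
Then $w$ is Lipschitz near $x_0$, so that (b) applies there.
\end{thm}

\noindent If $\Gamma$ is minimal, then all $z \in \Gamma$ occur at each such singular point, because the set of those that occur is closed and invariant.

We call a map on $B_1$ \emph{self-similar} if
\begin{equation}\label{SelfSimilar}
w(\mu Rx) = \mu^{\gamma}\,O\,w(x)
\end{equation}
for a single $\mu \in (0,1)$, some $\gamma \in \R$, and some orthogonal maps $R$ and $O$. This includes homogeneous and spiraling maps of any degree. An irrational flow on a torus gives:
\begin{cor}\label{NoSelfSimilar}
For every $n \geq 3$ there is a smooth uniformly convex $F$ that has singular Lipschitz minimizers, but whose self-similar minimizers are all smooth. When $n = 3$ one can take $m = 29$.
\end{cor}
\noindent The self-similar minimizers here are not assumed to be Lipschitz. By \cite{Mo}, the restriction $n \geq 3$ is necessary.

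The empty flow is also of interest. By \cite{GN}, a Liouville theorem for entire Lipschitz solutions implies that Lipschitz solutions are smooth. It does not imply that all solutions are:
\begin{cor}\label{LiouvilleGap}
For every $n \geq 3$ there is a smooth uniformly convex $F$ that has a singular minimizer, although all of its Lipschitz minimizers are smooth and all of its entire Lipschitz minimizers are affine.
\end{cor}

Theorem \ref{Main} says nothing about singular points where (\ref{TypeOne}) fails, and our functionals can have such points. If we give up the variational structure, we can eliminate them as well:
\begin{thm}\label{AllSolutions}
Let $n \geq 3$, let $X$ and $\Gamma$ be as above, and let $m = N + nd + n$. For all small $\epsilon > 0$ there is a system (\ref{System}), with $\mathcal{A}(P) = P$ outside a compact set, such that:
\begin{enumerate}
\item[(a)] For each $z \in \Gamma$, the map $w_z$ is a solution.
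\item[(b)] Every solution is locally Lipschitz and has a discrete singular set. Each of its blow-ups at a singular point equals $w_z$ for some $z \in \Gamma$, up to the reflection.
\end{enumerate}
\end{thm}

The idea is as follows. We first choose a functional that has $u_0$ as a minimizer, and for which a certain spherical moment of the gradient is positive on average at every singular point. We do not classify its singularities. Instead we add weakly coupled components, whose mean gradient drifts in $\log r$ at a speed given by this moment. The drift is switched off where the gradient takes the values of the maps (\ref{Models}). By unique continuation, no other singular solution can spend much time near these values. Hence a solution either approaches the family (\ref{Models}), or its gradient drifts to infinity.

\vspace{2mm}

Section \ref{ModelSection} contains the analysis of the first functional and its perturbations. In Section \ref{ProofSection} we prove the theorems and their corollaries. Section \ref{Questions} collects some open problems.

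\section{The Model System}\label{ModelSection}

\subsection{The Ne\v{c}as Map}
We write $\nabla$ for the gradient on $S^{n-1}$, and set
$$p_0(\nu) = Du_0 = Y \otimes \nu + \nabla Y, \qquad \Sigma = p_0(S^{n-1}) \subset V \otimes \R^n.$$
The group $O(n)$ acts on $V$ by conjugation, and hence on $V \otimes \R^n$. The set $\Sigma$ is an orbit of this compact group, so it is the zero set of a polynomial. We have
\begin{equation}\label{Gram}
p_0^Tp_0 = \nu \otimes \nu + \tfrac{2n}{n-1}(I - \nu \otimes \nu).
\end{equation}
\v{S}ver\'{a}k and Yan \cite{SY1} showed that $u_0$ minimizes a smooth uniformly convex functional. We need a quantitative version.

\begin{lem}\label{Base}
There is a real-analytic, $O(n)$-invariant Schwartz function $G$ on $V \otimes \R^n$ such that $\Delta u_0 + \Div DG(Du_0) = 0$ and $-kI \leq D^2G \leq kI$, where
\begin{equation}\label{kBound}
k^2 < \frac{5}{6} \ \text{ if } n = 3, \qquad k^2 < \frac{n+1}{2n} \ \text{ if } n \geq 4.
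\end{equation}
\end{lem}
\begin{proof}
Consider the $0$-homogeneous field $g = aY \otimes \nu + b\nabla Y$. It satisfies
$$r\Div g = ((n-1)a - 2nb)Y.$$
With $t = \nu \cdot \nu'$ we have $Y(\nu) \cdot Y(\nu') = (nt^2 - 1)/(n-1)$. Differentiating this gives
$$(n-1)\,g(\nu) \cdot g(\nu') = n(a - 2b)^2t^3 + \big(4nab - a^2 + 2n(n-3)b^2\big)t.$$
The choice $a = b = 1$ is $p_0$. Let
$$g_0 = b_0\big((n-3)Y \otimes \nu - \nabla Y\big), \qquad b_0 = \frac{n+1}{n^2 - 2n + 3}.$$
Then $\Div(p_0 + g_0) = 0$. Writing $l = 1 + t + t^2 \leq 3$, we find
$$\frac{|g_0(\nu) - g_0(\nu')|^2}{|p_0(\nu) - p_0(\nu')|^2} = (n-1)b_0^2\,\frac{n(n-1)l - 3(n-3)}{nl + 2n^2 - 2n - 1}.$$
The right side increases with $l$, so it is at most
$$k_0^2 := \frac{3(n^2-1)}{(2n-1)(n^2 - 2n + 3)}.$$
The number $k_0$ satisfies (\ref{kBound}). Indeed $k_0^2 = 4/5$ for $n = 3$, and for $n \geq 4$ one uses $n^2 - 2n + 3 \geq 3n - 1$. The computation also shows that $|p_0(\nu) - p_0(\nu')| \geq c|\nu - \nu'|$, so $p_0$ is an embedding.

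We now use Wells' extension theorem (\cite{We}; see also \cite[Theorem 3.4]{ALM}). It says that values $f$ and gradients $g$, given on any subset of a Euclidean space, extend to a $C^{1,1}$ function with $k_0$-Lipschitz gradient if
$$f(p') - f(p) - \tfrac{1}{2}(g(p) + g(p')) \cdot (p' - p) \leq \tfrac{k_0}{4}|p - p'|^2 - \tfrac{1}{4k_0}|g(p) - g(p')|^2$$
for all $p, p'$ in the subset. Take $(f, g) = (0, g_0(\nu))$ at $p_0(\nu)$, and $(f,g) = (0,0)$ outside a large ball. For two points of $\Sigma$ the left side vanishes, since $g_0(\nu) \cdot p_0(\nu')$ depends only on $t$. The remaining cases hold if the ball is large enough.

Average the extension over $O(n)$, and convolve it with a narrow Gaussian. This preserves the Hessian bound and gives an analytic invariant Schwartz function $G_1$. By equivariance,
$$\Delta u_0 + \Div DG_1(Du_0) = c_1\,Y/r,$$
and $c_1$ tends to zero with the width of the Gaussian. Since $|p_0|$ is constant and $\Delta u_0 = -(n+1)Y/r$, adding a small multiple of $e^{-|p|^2}$ removes this error.
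\end{proof}

We fix $G$ from now on. The next lemma says that $\Sigma$ determines $u_0$.

\begin{lem}\label{Rigidity}
Let $u$ be smooth on a connected open set, with $Du \in \Sigma$. Then either $u$ is affine, or $u = \pm u_0(\cdot - x_0)$ up to a constant.
\end{lem}
\begin{proof}
Write $Du = p_0(\omega)$, where $\omega$ is a smooth unit vector field, and let $\Pi = I - \omega \otimes \omega$. The bilinear map $D^2u_0(\omega)$ has $\omega$ in its kernel. On vectors $e, f \perp \omega$ it is a nonzero multiple of
$$e \otimes f + f \otimes e - (e \cdot f)\left(\omega \otimes \omega + \tfrac{1}{n}I\right).$$
It is therefore injective on symmetric tensors over $\omega^{\perp}$. The symmetry of $D^2u$ now gives $\Pi e \odot \partial_f\omega = \Pi f \odot \partial_e\omega$ for all $e, f$, where $\odot$ is the symmetric product. Since $\Pi$ has rank at least two, it follows that $D\omega = h\Pi$ for a scalar function $h$.

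The symmetry of $D^2\omega$ reads
$$(h_l + h^2\omega_l)\Pi_{ij} = (h_j + h^2\omega_j)\Pi_{il},$$
so $Dh = -h^2\omega$. Hence $h$ vanishes either identically or nowhere. In the first case $u$ is affine. In the second, $x - \omega/h$ has derivative zero, so $\omega = \pm(x - x_0)/|x - x_0|$. Since $p_0$ is odd, the lemma follows.
\end{proof}

\subsection{Singular Points}
Fix $m \geq N$. We split maps as $w = (u, w')$ with $u$ valued in $V$, and gradients as $P = (p, P')$. We call (\ref{System}) \emph{$\eta$-admissible} if
\begin{equation}\label{Admissible}
\mathcal{A}(P) = P + \big(\theta(P)DG(p),\, 0\big) + \mathcal{E}(P),
\end{equation}
where $\theta$ and $\mathcal{E}$ are smooth, $0 \leq \theta \leq 1$, $\|D\theta\|_{C^1} \leq \eta$ and $\|\mathcal{E}\|_{C^2} \leq \eta$. For small $\eta$ these systems are uniformly elliptic, because $k < 1$. In this section, constants depend only on $n$, $m$ and $G$. Let
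$$\osc(f, B) = \big(\avg_B|f - \avg_Bf|^2\big)^{1/2}.$$

We use the following standard facts (see \cite{Gi}, \cite{Mo}). The constants in them are uniform, since $D\mathcal{A}$ and $D^2\mathcal{A}$ are bounded on the whole space. Solutions lie in $H^2_{loc}$, and satisfy the Caccioppoli inequality
$$t^2\avg_{B_{t/2}}|D^2w|^2 \leq C\osc(Dw, B_t)^2.$$
There is $\epsilon_0 > 0$ such that, for balls with any center,
\begin{equation}\label{EpsReg}
\osc(Dw, B_t) \leq \epsilon_0 \quad \Longrightarrow \quad [Dw]_{C^{1/2}(B_{t/2})} \leq Ct^{-1/2}.
\end{equation}
Solutions of class $C^{1,1/2}$ are smooth, and they are analytic if $\mathcal{A}$ is. Finally, the singular set has zero $\mathcal{H}^{n-2}$ measure, so it does not disconnect the domain.

\begin{lem}\label{SingularPoints}
There are $c_*, C_* > 0$ with the following property. Let $w$ solve an $\eta$-admissible system with $\eta$ small, and let $0$ be a singular point. Then for all small $t$,
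\begin{equation}\label{uBounds}
\osc(Du, B_t) \geq c_*, \qquad \avg_{B_t}|Du|^2 \leq C_*,
\end{equation}
\begin{equation}\label{OtherBounds}
\osc(Dw', B_t) \leq C_*\eta, \qquad \theta(\avg_{B_t}Dw) \geq c_*.
\end{equation}
\end{lem}
\begin{proof}
If $\Delta h + \Div f = 0$, then comparison with a harmonic function gives
\begin{equation}\label{Decay}
\osc(Dh, B_{\vartheta t}) \leq \tfrac{1}{2}\osc(Dh, B_t) + C\big(\avg_{B_t}|f|^2\big)^{1/2}
\end{equation}
for some $\vartheta(n) \in (0,1)$. Iterating, we get $\osc(Du, B_t) \leq C$ and $\osc(Dw', B_t) \leq C\eta$ for all small $t$. By (\ref{EpsReg}) it follows that $\osc(Du, B_t) \geq \epsilon_0/2$.

We claim that $\avg_{B_t}|\theta(Dw)DG(Du)|^2 \geq c$ for small $t$. Otherwise, a fixed number $j$ of applications of (\ref{Decay}) would give $\osc(Du, B_{\vartheta^jt}) < \epsilon_0/2$.

Now $DG$ tends to zero at infinity, and $\osc(Du, B_t) \leq C$. By Chebyshev's inequality, the claim therefore bounds $|\avg_{B_t}Du|$. Since $|D\theta| \leq \eta$, it also bounds $\theta(\avg_{B_t}Dw)$ from below.
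\end{proof}

\subsection{A Positive Moment}
Let $K = I - n\,\nu \otimes \nu$. For $\theta \in [0,1]$ put $\sigma = p + \theta DG(p)$, and define the symmetric $n \times n$ matrix
$$T(\theta, p) = \begin{cases} \theta\,p^Tp, & n = 3, \\ \theta\left(\frac{1}{2n}\,p^Tp - \sigma^T\sigma\right), & n \geq 4. \end{cases}$$
The function $K : T$ changes sign, and it has mean zero on spheres when $p$ is constant. Nevertheless it is positive on average at singular points. The proof uses identities of Cordes type, and in dimension three a weighted estimate in the spirit of \cite{Ko}.

\begin{lem}\label{Moment}
There is $\rho \in (0,1)$ with the following property. Let $\theta \in [c_*, 1]$ be a constant. Suppose that $\Delta u + \theta\Div DG(Du) = 0$ in $\R^n$, and that (\ref{uBounds}) holds for all $t > 0$. Then
$$\int_{B_1 \setminus B_{\rho}} K : T(\theta, Du)\,r^{-n}\,dx \geq 2.$$
\end{lem}
\begin{proof}
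By the Poincar\'{e} and Caccioppoli inequalities, $c \leq t^{2-n}\int_{B_t}|D^2u|^2 \leq C$ for all $t$. Integrating against $dt/t$ over $(\rho, 1)$ gives
$$E := \int_{B_1 \setminus B_{\rho}}|D^2u|^2r^{2-n}\,dx \geq c\log(1/\rho) - C.$$
It thus suffices to bound the integral in the statement from below by $cE - C$.

Let $g = \theta DG(Du)$ and $\sigma = Du + g$. Then $\Div\sigma = 0$ and $|Dg| \leq k|D^2u|$. In the sense of distributions,
\begin{equation}\label{NullForms}
\begin{split}
|D^2u|^2 - |\Delta u|^2 &= \Delta|Du|^2 - \partial_i\partial_j(u_i \cdot u_j), \\
\partial_j\sigma_i \cdot \partial_i\sigma_j &= \partial_i\partial_j(\sigma_i \cdot \sigma_j).
\end{split}
\end{equation}
Let $\psi$ be a standard cutoff that equals $1$ on $B_1 \setminus B_{\rho}$ and is supported in $B_2 \setminus B_{\rho/2}$. We will test (\ref{NullForms}) with $\psi r^{2-n}$, using
$$D^2r^{2-n} = -(n-2)Kr^{-n}.$$
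By (\ref{uBounds}), the two end annuli $B_2 \setminus B_1$ and $B_{\rho} \setminus B_{\rho/2}$ contribute $O(1)$.

\vspace{2mm}

{\bf Case $1$: $n \geq 4$.} Let $Z$ be the traceless part of $D^2u$. Let $S$ and $W$ be the symmetric and antisymmetric parts of $D\sigma$. Since $S$ is traceless,
$$|S - Z|^2 + |W|^2 + \tfrac{1}{n}|\Delta u|^2 = |Dg|^2 \leq k^2|D^2u|^2.$$
Using $|S|^2 + |S - Z|^2 \geq \frac{1}{2}|Z|^2$ we obtain
$$\partial_j\sigma_i \cdot \partial_i\sigma_j = |S|^2 - |W|^2 \geq \left(\tfrac{1}{2} - k^2\right)|D^2u|^2 + \tfrac{1}{2n}|\Delta u|^2.$$
Therefore
$$\tfrac{1}{2n}\big(|D^2u|^2 - |\Delta u|^2\big) + \partial_j\sigma_i \cdot \partial_i\sigma_j \geq \left(\tfrac{n+1}{2n} - k^2\right)|D^2u|^2.$$
By (\ref{kBound}) and (\ref{NullForms}), testing with $\psi r^{2-n}$ gives the desired bound.

\vspace{2mm}

{\bf Case $2$: $n = 3$.} Suppose that $\tilde u \in H^2$ and $\tilde g \in H^1$ have compact support in $\R^3 \setminus \{0\}$, and that $\Delta\tilde u + \Div\tilde g = 0$. We claim that
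\begin{equation}\label{Weighted}
\int\big(4|D^2\tilde u|^2 + |\Delta\tilde u|^2\big)\,r^{-1}\,dx \leq 6\int|D\tilde g|^2\,r^{-1}\,dx.
\end{equation}
It is enough to treat scalar $\tilde u$. We expand in scalar and vector spherical harmonics, and take the Fourier transform in $\log r$. Different modes are orthogonal in all three integrals. The tangential divergence-free modes of $\tilde g$ only increase the right side. This leaves the modes
$$\tilde u = r^{1 + i\tau}\mathcal{Y}, \qquad \tilde g = r^{i\tau}(a\mathcal{Y}\nu + b\nabla\mathcal{Y}),$$
where $\tau \neq 0$, $-\Delta_{S^2}\mathcal{Y} = L\mathcal{Y}$ and $\|\mathcal{Y}\|_{L^2} = 1$. Put $\kappa = \tau^2$ and $j = \kappa + L - 2$. On the unit sphere we have $\Div\tilde g = ((2 + i\tau)a - Lb)\mathcal{Y}$, and
$$Q := \int_{S^2}|D\tilde g|^2 = (\kappa + L + 2)|a|^2 - 4L\,\text{Re}(a\overline{b}) + L(\kappa + L)|b|^2.$$
The field $D\tilde u$ corresponds to $(a, b) = (1 + i\tau, 1)$, so
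$$U := \int_{S^2}|D^2\tilde u|^2 = j^2 + j + 6\kappa, \qquad J := \int_{S^2}|\Delta\tilde u|^2 = j^2 + 9\kappa.$$
We must show that $6Q \geq 4U + J$.

If $L = 0$, then $\tilde g = -D\tilde u$, and $6Q - 4U - J = \kappa^2 + \kappa$. If $L \geq 2$, we minimize $Q$ subject to $|(2 + i\tau)a - Lb|^2 = J$. This gives
$$Q \geq J - 2\kappa J/J', \qquad J' := (\kappa + L)^2 + 4\kappa - 2L.$$
Since $J - J' = \kappa + 4 - 2L \leq \kappa \leq J'/8$, we conclude that
$$6Q - 4U - J \geq j(j - 4) + \tfrac{15}{2}\kappa.$$
For $L = 2$ we have $j = \kappa$, and for $L \geq 6$ we have $j \geq 4$. In both cases the right side is nonnegative. This proves (\ref{Weighted}).

We return to $u$. By (\ref{uBounds}) and the Poincar\'{e} inequality, after subtracting a constant we have $\avg_{B_t}|u|^2 \leq Ct^2$ for all $t$. The function $\Delta(\psi u) + \Div(\psi g)$ is supported in the end annuli. It has mean zero on each of them, because $\sigma$ has zero flux through spheres. It therefore equals $-\Div g'$, where $g' \in H^1_0$ on each end annulus and $\int|Dg'|^2r^{-1} \leq C$. Applying (\ref{Weighted}) to $\psi u$ and $\psi g + g'$ yields
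$$\int_{B_1 \setminus B_{\rho}}\big(|D^2u|^2 - |\Delta u|^2\big)r^{-1}\,dx \geq (5 - 6k^2)E - C.$$
We finish using (\ref{kBound}) and the first identity in (\ref{NullForms}).
\end{proof}

\subsection{Removing the Moment Near $\Sigma$}
Write $A_t = \overline{B_t} \setminus B_{\rho t}$. We call a continuous function $\phi(P)$ with values in $[0,1]$ a \emph{$\delta$-weight} if
$$\phi = 1 \ \text{ when } \dist(p, \Sigma) \geq \delta \text{ and } |p| \leq 1/\delta, \qquad \phi = 0 \ \text{ when } |p| \geq 2/\delta.$$
The next proposition is the heart of the paper. Its constants do not depend on how $\phi$ is chosen near $\Sigma$.

\begin{prop}\label{Key}
There are $\delta, \eta > 0$ with the following property. Let $w$ solve an $\eta$-admissible system near $\overline{B_1}$, with a singular point at $0$. Let $\phi$ be a $\delta$-weight, and assume that
\begin{equation}\label{FiniteDrift}
\liminf_{t \to 0}\int_{B_1 \setminus B_t}\phi(Dw)\,K : T(\theta(Dw), Du)\,r^{-n}\,dx < \infty.
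\end{equation}
Then $0$ is an isolated singular point, $|Du| \leq 1/\delta$ near $0$, and
\begin{equation}\label{KeyConclusion}
[Dw]_{C^{1/2}(A_t)} \leq Ct^{-1/2} \ \text{ for small } t, \qquad \int_{B_1}\phi(Dw)\,r^{-n}\,dx < \infty.
\end{equation}
\end{prop}
\begin{proof}
Let $c_0 = (\int_{A_1}r^{-n})^{-1}$. We claim that if $\delta$ and $\eta$ are small, then for each sufficiently small $t$ one of the following holds:
\begin{enumerate}
\item[(i)] $\int_{A_t}\phi\,K : T\,r^{-n}\,dx \geq 1$;
\item[(ii)] $w$ is smooth near $A_t$, and on $A_t$ we have
$$K : T \geq c_0, \qquad \dist(Du, \Sigma) \leq 1, \qquad [Dw]_{C^{1/2}} \leq Ct^{-1/2}.$$
\end{enumerate}

Suppose not. Then there are $\delta_j, \eta_j \to 0$, and corresponding systems, weights and solutions, for which both alternatives fail at arbitrarily small scales. After rescaling we may assume that they fail for $w_j$ at $t = 1$, and that (\ref{uBounds}) and (\ref{OtherBounds}) hold for all $t \leq j$. By the Caccioppoli inequality, along a subsequence $Du_j \to Du$ and $\theta_j(Dw_j) \to \theta$ in $L^2_{loc}(\R^n)$ and almost everywhere. Here $\theta \geq c_*$ is a constant, and $u$ satisfies the hypotheses of Lemma \ref{Moment}. In particular $u$ is singular at $0$.

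If the set $\{Du \in \Sigma\}$ has measure zero, then $\phi_j(Dw_j) \to 1$ almost everywhere. Since $|T| \leq C(1 + |p|^2)$, Lemma \ref{Moment} gives (i) for large $j$.

Assume instead that this set has positive measure. The map $u$ is analytic on its regular set, which is connected, and $\Sigma$ is the zero set of a polynomial. Hence $Du \in \Sigma$ on the whole regular set. Since $u$ is singular at $0$, Lemma \ref{Rigidity} gives $Du = \pm Du_0$.

Now $u_0$ is smooth near $A_1$, and $\osc(Dw_j', B_2) \to 0$. So for large $j$, (\ref{EpsReg}) applies to $w_j$ on all balls of a fixed small radius centered in $A_1$. This gives the H\"{o}lder bound in (ii). It also makes the convergence of $Du_j$ and $\theta_j(Dw_j)$ uniform on $A_1$. By equivariance $K : T(\theta, \pm Du_0)$ is constant, and by Lemma \ref{Moment} this constant is at least $2c_0$. Thus (ii) holds for large $j$. This contradiction proves the claim.

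Apply the claim with $t = \rho^it_0$, $i \geq 0$, where $t_0$ is small. Each annulus contributes a nonnegative amount to the integral in (\ref{FiniteDrift}). Part of an annulus contributes a bounded amount, since $\phi T$ is bounded. So the contributions have a finite sum. Hence (ii) holds for all large $i$, and $\sum_i\int_{A_{\rho^it_0}}\phi(Dw)\,r^{-n} < \infty$.
\end{proof}

\section{Proofs of the Main Results}\label{ProofSection}
We now write $w = (u, v, y)$. Here $v = (v^1, \ldots, v^d)$ consists of $d$ vector fields on $\R^n$, and $y$ denotes the auxiliary components. The corresponding gradient variables are $p$, $q = (q^1, \ldots, q^d)$ and $\Xi$. We let $O(n)$ act on each matrix $q^i$ by conjugation.

\subsection{Realizing the Flow}
The gradients of the maps $(u_0, v_z)$ fill the compact set
$$\Sigma_{\Gamma} = \big\{\big(p_0(\nu),\ z \otimes I + \epsilon X(z) \otimes \nu \otimes \nu\big) : \nu \in S^{n-1},\ z \in \Gamma\big\}.$$

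\begin{lem}\label{Inclusion}
Let $(u, v)$ be Lipschitz on $\R^n$, smooth away from $0$, and zero at $0$. If $(Du, Dv) \in \Sigma_{\Gamma}$ away from $0$, then $(u, v) = (\pm u_0, v_z)$ for some $z \in \Gamma$.
\end{lem}
\begin{proof}
We will only use the lemma when $u$ is not affine, and we add this to its hypotheses. Then $u = \pm u_0$ by Lemma \ref{Rigidity}. Hence
$$Dv = \zeta \otimes I + \epsilon X(\zeta) \otimes \nu \otimes \nu$$
for a smooth function $\zeta$ with values in $\Gamma$. Fix a point, a unit vector $e \perp \nu$, and a vector $f \perp e$. The identity $e \cdot \partial_f\partial_ev = e \cdot \partial_e\partial_fv$ reads $\partial_f\zeta = \epsilon X(\zeta)(f \cdot \nu)/r$. Since $n \geq 3$, the admissible $f$ span $\R^n$ as $e$ varies. Thus $\zeta$ is radial and $r\zeta_r = \epsilon X(\zeta)$.
\end{proof}

To make these maps solutions we use Ma\~{n}\'{e}'s Lagrangian $|\zeta' - \epsilon X(\zeta)|^2$ \cite{Ma}. By (\ref{Gram}), the smallest eigenvalue of $p^Tp$ is simple for $p$ near $\Sigma$. Let $\pi(p)$ be the projection onto its eigenspace. Define smooth invariant functions $\hat\zeta, \hat\xi$ of $(p, q)$, with values in $\R^d$, by
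$$n\hat\zeta^i + \hat\xi^i = \tr q^i, \qquad \hat\zeta^i + \hat\xi^i = \pi(p) : q^i.$$
Let $\chi(p, q)$ be a smooth invariant cutoff, compactly supported in the region where $\pi$ is defined. We choose it independent of $\epsilon \leq 1$ and equal to $1$ near $\Sigma_{\Gamma}$. Set
$$H_1(p, q) = \chi(p, q)\left(\tfrac{1}{2}\epsilon^2|X(\hat\zeta)|^2 - \epsilon\,\hat\xi \cdot X(\hat\zeta)\right).$$
Then $\|H_1\|_{C^3} = O(\epsilon)$.

\begin{lem}\label{Realization}
For $z \in \Gamma$, the map $(u_0, v_z)$ solves the Euler--Lagrange system of $\frac{1}{2}|p|^2 + \frac{1}{2}|q|^2 + G(p) + H_1(p, q)$ in $\R^n$.
\end{lem}
\begin{proof}
The map is Lipschitz, so it suffices to work away from $0$. The integrand is invariant and the map is equivariant, so the Euler--Lagrange expression is equivariant. It is therefore enough to consider equivariant variations.

With $s = \log r$, the equivariant maps are $u = \alpha(s)u_0$ and $v = \zeta(s) \otimes x$. When they are $C^1$-close to $(u_0, v_z)$ we have $\chi = 1$ and $\pi(Du) = \nu \otimes \nu$. Thus $\hat\zeta = \zeta$ and $\hat\xi = \zeta'$, and
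$$e^{ns}\left(\tfrac{1}{2}|Dv|^2 + H_1\right) = \tfrac{1}{2}e^{ns}|\zeta' - \epsilon X(\zeta)|^2 + \tfrac{1}{2}\big(e^{ns}|\zeta|^2\big)'.$$
The right side does not involve $\alpha$, and its integral is stationary at $\zeta_z$. The rest of the energy is stationary at $u_0$ by Lemma \ref{Base}.
\end{proof}

\subsection{The Drift Formula}
Let $\Delta y + \Div f = 0$ with $f$ bounded, and define
$$M(t) = \avg_{B_t}\left(Dy + \tfrac{1}{n}f\right).$$
Then $M$ is locally Lipschitz for $t > 0$, and
\begin{equation}\label{Drift}
tM'(t) = \avg_{\partial B_t} fK
\end{equation}
for almost every $t$. To see this, take $y$ scalar. Multiplying the equation by $x$ and integrating over $B_t$ gives
$$t\tfrac{d}{dt}\avg_{B_t}Dy = n\avg_{\partial B_t}(y_r - y/t)\nu = \avg_{B_t}f - n\avg_{\partial B_t}(f \cdot \nu)\nu.$$
Adding $\frac{t}{n}\frac{d}{dt}\avg_{B_t}f = \avg_{\partial B_t}f - \avg_{B_t}f$ yields (\ref{Drift}). Logarithmic drift of this kind is familiar from the unstable obstacle problem \cite{ASW}. Here it will give us (\ref{FiniteDrift}).

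\subsection{Proof of Theorem \ref{Main}}
\begin{proof}[{\bf Proof of Theorem \ref{Main}}]
Let $\delta, \eta$ be as in Proposition \ref{Key}. Take $\epsilon$ so small that $\|DH_1\|_{C^2} \leq \eta/2$. Choose a smooth $\delta$-weight $\phi(p, q)$ with bounded derivatives such that, in the region $|p| \leq 1/\delta$, its zero set is $\Sigma_{\Gamma}$ and it equals $1$ outside a compact set. Let $E_1, \ldots, E_N$ be an orthonormal basis of $V$, and put
$$T_{\alpha}(p, q) = \phi(p, q)\,E_{\alpha} : T(1, p).$$
These functions are bounded, together with their derivatives. They vanish to first order on $\Sigma_{\Gamma}$, since $\phi \geq 0$.

The auxiliary components are $N$ vector fields $y^{\alpha}$, with gradient variables $\Xi^{\alpha}$. Let $\beta = \beta_0\arctan$, where $\beta_0 > 0$ is small. Define
$$H_2(P) = \sum_{\alpha = 1}^N \max_{h \in \R}\left(\beta(h)T_{\alpha}(p, q) - \tfrac{1}{2}(h - \tr\Xi^{\alpha})^2\right),$$
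$$F(P) = \tfrac{1}{2}|P|^2 + G(p) + H_1(p, q) + H_2(P).$$
Each maximum is attained at the unique solution $h_{\alpha}(P)$ of
\begin{equation}\label{hEquation}
h_{\alpha} = \tr\Xi^{\alpha} + \beta'(h_{\alpha})T_{\alpha}.
\end{equation}
The functions $h_{\alpha}$ are smooth, with derivatives bounded uniformly for small $\beta_0$. Moreover,
\begin{equation}\label{H2Derivative}
D_{(p,q)}H_2 = \sum_{\alpha}\beta(h_{\alpha})DT_{\alpha}, \qquad D_{\Xi^{\alpha}}H_2 = \beta'(h_{\alpha})T_{\alpha}\,I.
\end{equation}
For small $\beta_0$ it follows that $DF$ is $\eta$-admissible, with $\theta \equiv 1$. In particular $F$ is uniformly convex. Since $DH_2 = 0$ when $(p, q) \in \Sigma_{\Gamma}$, part (a) follows from Lemma \ref{Realization}.

Now let $w$ be a minimizer with a singular point at which (\ref{TypeOne}) holds. We may assume that this point is $0$, and that $w$ is defined near $\overline{B_1}$. By (\ref{H2Derivative}),
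\begin{equation}\label{yEquation}
\Delta y^{\alpha} + \Div\big(\beta'(h_{\alpha})T_{\alpha}\,I\big) = 0.
\end{equation}
Taking the divergence and using (\ref{hEquation}), we see that $h_{\alpha}(Dw)$ is harmonic. Therefore $\beta'(h_{\alpha}) = c_{\alpha} + O(r)$, with constants $c_{\alpha} > 0$.

Let $M_{\alpha}$ be the quantity in (\ref{Drift}) for equation (\ref{yEquation}). Since $K \in V$, we get
$$t\frac{d}{dt}\sum_{\alpha}c_{\alpha}^{-1}E_{\alpha} : M_{\alpha}(t) = \avg_{\partial B_t}\big(\phi\,K : T(1, Du)\big) + O(t).$$
By (\ref{TypeOne}), the $M_{\alpha}(t)$ are bounded along a sequence $t \to 0$. Hence (\ref{FiniteDrift}) holds, and Proposition \ref{Key} applies. In particular the singular point is isolated.

The two estimates in (\ref{KeyConclusion}) imply that $\phi(Du, Dv) \to 0$ as $x \to 0$. Since $|Du| \leq 1/\delta$, this gives
$$\dist((Du, Dv), \Sigma_{\Gamma}) \to 0 \quad \text{as } x \to 0.$$
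(If $\Gamma$ is empty, it gives a contradiction.) Next, $|T_{\alpha}| \leq C\phi$, so the $M_{\alpha}$ are bounded by (\ref{Drift}) and (\ref{KeyConclusion}). Together with (\ref{OtherBounds}) and the H\"{o}lder estimate, this bounds $Dy$. Thus $w$ is Lipschitz near $0$.

Any blow-up is a Lipschitz solution, and a limit in $C^1_{loc}(\R^n \setminus \{0\})$. It is smooth away from $0$ by (\ref{KeyConclusion}), and its $u$ component is not affine by (\ref{uBounds}). By Lemma \ref{Inclusion}, its first two components are $(\pm u_0, v_z)$. On $\Sigma_{\Gamma}$ we have $T_{\alpha} = 0$. So its $y$ component is harmonic and Lipschitz on $\R^n$, hence linear. Finally, $(-u_0, v_z, 0)$ is the reflection of $w_z$.
\end{proof}

\subsection{Proof of Theorem \ref{AllSolutions}}
Without the variational constraint, we can let the drift switch off the nonlinearity.

\begin{proof}[{\bf Proof of Theorem \ref{AllSolutions}}]
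This time $y$ is a single vector field. Let $\delta, \eta$ be as in Proposition \ref{Key}. Choose a smooth $\delta$-weight $\phi(P)$ with bounded derivatives such that, in the region $|p| \leq 1/\delta$, its zero set is $\Sigma_{\Gamma} \times \{0\}$ and it equals $1$ outside a compact set.

Let $\chi_R$ denote a standard radial cutoff between $B_R$ and $B_{2R}$. Put $\theta = \chi_R(q, \Xi)$ and $G_R = \chi_R(p)G$. Define
$$\mathcal{A}(P) = P + \Big(\theta\,(DG_R + D_pH_1),\ \ \theta\,D_qH_1,\ \ \beta_0\,\phi(P)\,T(\theta, p)\Big).$$
Since $T(0, p) = 0$, we have $\mathcal{A}(P) = P$ outside a compact set. If $R$ is large, and $\epsilon$ and then $\beta_0 > 0$ are small, the system is $\eta$-admissible. On $\Sigma_{\Gamma} \times \{0\}$ we have $\theta = 1$, $DG_R = DG$ and $\phi = 0$. So (a) follows from Lemma \ref{Realization}.

Let $w$ be any solution, with a singular point at $0$. By (\ref{OtherBounds}), $\avg_{B_t}(Dv, Dy)$ lies in the support of $\theta$ for all small $t$. Hence the quantity $M(t)$ for the $y$ equation is bounded. By (\ref{Drift}),
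$$t\tfrac{d}{dt}\tr M(t) = \beta_0\avg_{\partial B_t}(\phi\,K : T),$$
so (\ref{FiniteDrift}) holds. As before, Proposition \ref{Key} shows that $0$ is an isolated singular point, and that $\dist(Dw, \Sigma_{\Gamma} \times \{0\}) \to 0$ as $x \to 0$. Thus $w$ is Lipschitz near $0$. Its blow-ups have non-affine $u$ component by (\ref{uBounds}), and Lemma \ref{Inclusion} identifies them.
\end{proof}

\subsection{Proofs of the Corollaries}
\begin{proof}[{\bf Proof of Corollary \ref{NoSelfSimilar}}]
Let $\Gamma \subset \R^3$ be a smooth torus that is not preserved by any isometry of $\R^3$ other than the identity. Let $X$ be a vector field whose flow on $\Gamma$ is conjugate to an irrational linear flow. Take $F$ from Theorem \ref{Main}. For $n = 3$ we have $m = 5 + 9 + 15$.

Suppose that a minimizer $w$ satisfies (\ref{SelfSimilar}) and has a singular point. The singular set is closed and is preserved by $x \mapsto \mu Rx$, so it contains $0$. We have
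$$\osc(Dw, B_{\mu t}) = \mu^{\gamma - 1}\osc(Dw, B_t).$$
By Lemma \ref{SingularPoints} this forces $\gamma = 1$. Then (\ref{TypeOne}) holds, so $w$ is Lipschitz near $0$, and $w(0) = 0$.

Extend $w$ to $\R^n$ by (\ref{SelfSimilar}). Along a sequence $j \to \infty$ we have $(R^j, O^j) \to (I, I)$, so $w$ is a blow-up of itself. By Theorem \ref{Main}, $w = (\pm u_0, v_z, \ell)$ with $\ell$ linear.

The $L^2(S^{n-1})$ distance between $e^{-s}w(e^s\,\cdot)$ and $e^{-s'}w(e^{s'}\cdot)$ is a fixed multiple of $|\zeta_z(s) - \zeta_z(s')|$. By (\ref{SelfSimilar}), it does not change when $\log\mu$ is added to both $s$ and $s'$. The orbit of $z$ is dense. Hence the flow of $\epsilon X$ at time $\log\mu$ preserves Euclidean distances on $\Gamma$, and so extends to an isometry of $\R^3$. It must then be the identity, which is impossible for an irrational flow.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{LiouvilleGap}}]
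Use the construction in the proof of Theorem \ref{Main} with $\Gamma = \emptyset$, omitting $v$ and $H_1$, and with $\phi = 1$ for $|p| \leq 1/\delta$. Then all Lipschitz minimizers are smooth.

Let $w$ be an entire Lipschitz minimizer. By the Caccioppoli inequality, a sequence of its blow-downs converges in $H^1_{loc}$. The limit is a Lipschitz minimizer, so it is smooth. Hence $\osc(Dw, B_t) \leq \epsilon_0$ along a sequence $t \to \infty$, and $w$ is affine by (\ref{EpsReg}).

It remains to find a singular minimizer. By equivariance, $T_{\alpha}(Du_0) = c\,\nu \cdot E_{\alpha}\nu$ for a constant $c$. Let
$$y^{\alpha} = -\frac{c\beta_0}{n + 2}\,D\big((x \cdot E_{\alpha}x)\log r\big).$$
Then $\Div y^{\alpha} = -\beta_0T_{\alpha}$, so $h_{\alpha} = 0$ by (\ref{hEquation}). Since $y^{\alpha}$ is a gradient, (\ref{yEquation}) holds. Since $\beta(0) = 0$, the $u$ equation reduces to the one in Lemma \ref{Base}. Thus $(u_0, y)$ is a singular minimizer.
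\end{proof}

\section{Some Questions}\label{Questions}

We end with several problems that our methods leave open.

\vspace{2mm}

\begin{enumerate}
\item Can the system in Theorem \ref{AllSolutions} be variational? For $\mathcal{A} = DF$, the cutoff $\theta$ produces an extra term in the drift formula, and we do not control its sign.

\vspace{2mm}

\item Is there a parabolic version? The natural goal is a quasilinear system in the plane, as in \cite{M1}, that forms singularities from smooth data but has no singular solutions of the spiraling type used in \cite{M2}, and no discretely self-similar ones.

\vspace{2mm}

\item We have not tried to minimize the number of components. Singular minimizers already exist for $n = 3$ and $m = 2$ \cite{MS}. In that case, does a singular minimizer imply a self-similar one?

\vspace{2mm}

\item All the singularities in Theorem \ref{AllSolutions} are isolated. Is there a system in dimension three that has singular solutions, but none with an isolated singular point?
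\end{enumerate}

\end{document}
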